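# Strange attractors and SRB measures in the Mackey–Glass equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass delay equation has chaotic dynamics. The result holds for every exponent $n>(5+\sqrt5)/2$, including the classical values $9.65$ and $10$, and for every sufficiently large delay. For a positive-measure set of production rates, the equation has an attractor carrying a physical Sinai–Ruelle–Bowen (SRB) measure. For suitable production rates it also has generically unfolding homoclinic tangencies, horseshoes, and infinitely many coexisting stable periodic orbits. The proof uses no computer assistance.

## 1. Introduction

After a rescaling of time, the Mackey–Glass equation [MG] is
$$x'(t)=-x(t)+\beta f(x(t-\tau)),\qquad f(x)=\frac{x}{1+x^n}.\tag{1}$$
It generates a semiflow $x_0\mapsto x_t=x(t+\cdot)$ on $\mathcal C=C([-\tau,0],(0,\infty))$. Chaos in (1) has been observed numerically since 1977. Proving it is a long-standing problem; see Walther's survey [W] and [HLM], where it is stated as a conjecture.

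**Previous results.** Chaos has been proved for delay equations with specially constructed nonlinearities. An der Heiden and Walther [HW] treated smoothed step functions, Lani-Wayda and Walther [LWW] functions with several humps, and Lani-Wayda [LW] functions with one hump.

For (1) itself, the strongest results concern periodic orbits. Bartha, Krisztin and Vígh [BKV] obtained stable ones for large $n$. Szczelina and Zgliczyński [SZ], and recently Loh and Mireles James [LM], gave computer-assisted existence proofs in the numerically chaotic regime. Hénot, Lessard and Mireles James [HLM] computed transverse homoclinic orbits, without proof. To my knowledge, neither positive entropy nor an SRB measure has been established for (1) at any parameter value.

**Theorem 1.** *Let $n>(5+\sqrt5)/2=3.618\ldots$ be real. For every sufficiently large $\tau$ the following hold.*

**(a)** *For a set of $\beta$ of positive Lebesgue measure, (1) has a compact, asymptotically stable invariant set $\Lambda\subset\mathcal C$ carrying an ergodic SRB measure $\mathfrak m$. That is, $\mathfrak m$ has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. Its entropy is positive.*

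*The measure is physical in the following sense. There are a nonempty open set $\mathcal V\subset\mathcal C$ and a $C^1$ submersion $\Pi:\mathcal V\to\mathbb R^2$ such that $t^{-1}\int_0^t\delta_{x_r}\,dr\to\mathfrak m$ whenever $x_0\in\mathcal V$ and $\Pi(x_0)$ lies outside a fixed Lebesgue null set.*

**(b)** *At some $\beta_*$, a hyperbolic periodic orbit has a quadratic homoclinic tangency that unfolds generically with $\beta$. For an open interval of $\beta$ it has a transverse homoclinic orbit, and an iterate of a Poincaré map has an invariant set on which it is conjugate to the full two-shift.*

**(c)** *For a residual subset of some interval of $\beta$, (1) has infinitely many asymptotically stable periodic orbits.*

The values of $\beta$ obtained are exponentially large in $\tau$. The theorem says nothing about the frequently simulated parameters $\beta=\tau=2$.

**Method.** We follow the strategy that Caby [C] used for the Rössler system. One exploits extreme dissipation to verify that the fold of a return map lands on a saddle and crosses it with nonzero speed. One then applies the theory of Hénon-like attractors [BC, MV, WY1] and suspends the resulting measure.

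In [C] the return map is planar and the verification uses interval arithmetic. Here the phase space is infinite-dimensional, and the verification uses a singular limit. We show that a Poincaré map of (1) has an attracting invariant surface on which it converges, as $\tau\to\infty$, to the explicit embedding
$$F_\mu(\xi,\eta)=(\xi',\ \sigma\eta-K\xi'),\qquad \xi'=\log\bigl(1+e^{\mu+A\eta-(A-1)\xi}\bigr).\tag{2}$$
The second iterate of (2) is Hénon-like.

Max-plus limits of delay equations appear in [MN], and large-parameter reductions to finite-dimensional maps in [GK]. Reduction to a surface was used to construct SRB measures for forced parabolic equations in [LWY].

**Notation.** Put
$$k=n-1,\qquad \kappa=n-2,\qquad h=1/k,\qquad H=1+h=n/k.$$
The hypothesis on $n$ gives $\kappa^2>k$, $\kappa>1$ and $h<1/2$. Throughout, $N$ is a large odd integer, chosen before $\tau$, and
$$A=k^N,\qquad K=k^2-1,\qquad \sigma=k^2\kappa^{N-1}.$$
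Let $\psi(u)=\log f(e^u)$ and $\bar\psi(u)=\min(u,-ku)$. Then $|\psi-\bar\psi|\le\log2$, and every derivative of $\psi$ is bounded.

## 2. A piecewise linear periodic pattern

Fix $T>0$, put $L=\tau/T$, and let $\tau\to\infty$ with $\lambda:=\log\beta=L+o(L)$. Equation (1) reads
$$e^tx(t)=x(0)+\beta\int_0^te^rf(x(r-\tau))\,dr.\tag{3}$$
Suppose $L^{-1}\log x(Ls)$ converges uniformly on $[-T,0]$ to a continuous function $y$. Apply Laplace's principle to (3), one delay interval at a time. The convergence then extends to every bounded interval, and the limit satisfies
$$s+y(s)=\max\Bigl\{y(0),\ \max_{0\le r\le s}\bigl[r+1+\bar\psi(y(r-T))\bigr]\Bigr\},\qquad s\ge0.\tag{4}$$

We construct a periodic solution of (4). Let
$$\phi(a,b)=kb-\kappa(a+H),\qquad p_*=h^2-1,\qquad \varepsilon=\frac{Hk^{-N}(1-k^{-2})}{\kappa^{N-1}-1},$$
$$p_m=p_*+(-\kappa)^m\varepsilon,\qquad z=p_0-H+Hk^{-N},\qquad T=h-z,$$
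$$q_m=z+H(1-k^{m-N})\quad(0\le m\le N),\qquad q_{N+1}=z+H(1-k^{-N-1}).$$
This fixes $T$. Direct substitution gives $q_0=p_0$, $q_N=z$, $p_{N-1}=z+H(1-k^{-N-2})$, and
$$\begin{gathered}
\phi(p_m,0)=p_{m+1},\qquad \phi(z,q_m)=q_{m+1}\quad(m<N),\\
\phi(z,p_{N-1})=q_{N+1},\qquad \phi(z,q_{N+1})=q_0.
\end{gathered}\tag{5}$$
As $N\to\infty$, we have $z\to p_*-H$, and $p_m\to p_*$ uniformly for $m\le N+2$. For large $N$,
$$q_m<\min(p_{m-1},p_m)\quad(1\le m\le N),\qquad p_N<q_{N+1}<p_{N+1},\qquad p_{N+2}<q_0.\tag{6}$$
The first inequality follows from $q_m-p_*=\varepsilon-Hk^{-N}(k^m-1)$, since $k^m-1\ge\kappa^m$ and $2\varepsilon<Hk^{-N}$. The others follow from
$$p_{N+2}<p_N<p_*<q_0<q_{N+1}<p_{N-1}<p_{N+1}.$$

Define the *tent* $\wedge_{a,b}(s)=\min\{k(s-a),\,b-s\}$. On $[-T,0]$ put
$$y_0=y_{N+2}=\max\{z-s,\ \wedge_{z,q_0},\ ks\},$$
$$y_m=\max\{z-s,\ \wedge_{z,q_m},\ \wedge_{p_{m-1},p_m},\ ks\}\qquad(1\le m\le N+1).$$

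**Lemma 2.** *For $N$ large and $0\le m\le N+1$, equation (4) carries $y_m$ to $y_{m+1}$ in time $2T+1-h$.*

*Proof.* Extend $y=y_m$ by (4). Put
$$g_m(s)=s+\bar\psi(y(s)),\qquad I_m(s)=s-1+y(s+T).$$
Since $y(-T)=h$ and $y(0)=0$, equation (4) says that $I_m(s)=\max_{[-T,s]}g_m$.

On a descending piece $y=b-s$, the function $g_m$ equals $b$ where $y<0$ and $ns-kb$ where $y>0$. On an ascending piece $y=k(s-a)$, it equals $ns-ka$ where $y<0$ and is strictly decreasing where $y>0$.

In particular $I_m(s)=ns-kz$ on $[-T,z]$, so $y(s)=ks$ on $[0,h]$. As $s+y(s)$ is nondecreasing, $y(s)\ge H-s$ for $s\ge h$. Hence $g_m<0$ on $(0,1)$, and $I_m=0$ on $[0,1]$.

By (6), the interval $[z,0]$ splits into *cells*. On the cell with label $(a,b)$,
$$I_m(s)=\max\{a,\ ns-kb\}.$$
The two expressions agree at the *vertex* $(a+kb)/n$, an interior point of the cell. The labels are as follows.

| $m$ | left cell | middle cells | right cell |
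|---|---|---|---|
| $0$ | $(z,q_0)$ | none | $(p_0,0)$ |
| $1,\dots,N-1$ | $(z,q_m)$ | $(q_m,p_{m-1})$, then $(p_{m-1},p_m)$ if $m$ is even | $(p_m,0)$ |
| $N$ | $(z,p_{N-1})$ | none | $(p_N,0)$ |
| $N+1$ | $(z,q_{N+1})$ | $(kp_N-\kappa q_{N+1},\,p_{N+1})$ | $(p_{N+1},0)$ |

The cell boundaries are the zeros of $y$, its negative local maximum when there is one, and its positive local minimum when $m=N+1$. Denote the left endpoint of the right cell by $\hat p_m$. It tends to $p_*$ as $N\to\infty$.

Every label has $b-a<H$. On each cell, therefore, $y(s+T)\ge1-(b-a)/H>0$. It follows that
$$y(s+T)>0\qquad(-T<s<1).\tag{7}$$
Let $\tilde y(s)=y(2T+1-h+s)$. A second application of (4), using (7), gives
$$s+\tilde y(s)=\max_{[z-1,s]}J_m,\qquad J_m(s):=ns-kI_m(s+1-h),\qquad z-1\le s\le h.\tag{8}$$
The initial values agree because $\tilde y(z-1)=y(T)=1$ and $J_m(z-1)=z$.

The function $J_m$ is continuous, with slopes $n$ and $-n\kappa$. It first decreases from the value $z$. On the translate by $h-1$ of a cell $(a,b)$, it rises along $ns-ka$ to the value $\phi(a,b)$ and then falls. On $[h-1,h]$ it equals $ns$. Consequently $\tilde y$ is the maximum of $z-s$, $ks$, and the tents $\wedge_{a,\phi(a,b)}$ over all cells.

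As $N\to\infty$, every middle cell has $b=p_*+o(1)$ and $b-a\le hH+o(1)$. Since $\kappa^2>k$, it satisfies
$$\phi(a,b)=b-\kappa\bigl(H-(b-a)\bigr)\le p_*-\frac{\kappa^2}{k}H+o(1)<z.\tag{9}$$
Its tent therefore lies below $z-s$. By (5), the left and right cells give the tents of $y_{m+1}$. When $m=N+1$, the tent from the right cell lies below $\wedge_{z,q_0}$, because $p_{N+2}<q_0$. ∎

At stage $N$ the left tent has just disappeared, since $q_N=z$. This equality will produce the nonlinearity in (2).

## 3. The return map up to $o(1)$

Fix $N$ and take any sequence $\tau\to\infty$ with $\lambda=L+o(L)$. Put
$$Z=-\tau+h(\lambda-\log n),\qquad B_{U,Q}(t)=e^Q\Bigl[1-\bigl(1+\kappa^{-1}e^{nt-kU-Q}\bigr)^{-\kappa}\Bigr].$$
The function $B_{U,Q}$ increases from $0$ to $e^Q$, and
$$B_{U,Q}'(t)=ne^{nt}\bigl(e^U+\kappa^{-1}e^{nt-\kappa U-Q}\bigr)^{-k}\le nB_{U,Q}(t).\tag{10}$$
Define profiles
$$\Gamma_{U,Q}(t)=e^{-t}\bigl(e^Z+B_{U,Q}(t)+e^{nt}\bigr),\qquad -\tau\le t\le0.$$
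Call a sequence of initial functions $x_0$ *admissible* if $\log(x_0/\Gamma_{U,Q})$ is uniformly bounded, where
$$U=Lz+o(L),\qquad Q=Lq_0+o(L),\qquad U-Z\to+\infty.$$
For such data $L^{-1}\log x_0(Ls)\to y_0(s)$, so Lemma 2 describes the solution on the logarithmic scale.

### 3.1 Uniform smoothness

**Lemma 3.** *Let $u=\log x$, and consider times up to a fixed multiple of $\tau$.*

*(i) Each Fréchet derivative of order at least one of $(u_0,\lambda)\mapsto u$ is bounded in the sup norms, independently of $u_0,\lambda,\tau$.*

*(ii) For admissible data and $t\ge8\tau$, the derivatives of orders $1,\dots,6$ of $(u_0,\lambda,t)\mapsto u_t$ are bounded independently of $\tau$.*

*Proof.* (i) Let $\mathfrak n$ be a finite positive measure. The derivatives of $g\mapsto\log\int e^g\,d\mathfrak n$ are joint cumulants with respect to a probability measure, so their norms are bounded independently of $g$ and $\mathfrak n$. By (3), each delay step is a composition of such functionals with $\psi$ and affine maps.

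(ii) We have $u'=e^\Theta-1$, where $\Theta(t)=\lambda+\psi(u(t-\tau))-u(t)$. First let $x_0=\Gamma_{U,Q}$. Then $-1\le u'\le k$ on $[-\tau,0]$ by (10), and $\Theta(0)\to\log n$. If $|u'|\le b$ on one delay interval, then $\Theta'\le kb+1-e^\Theta$ on the next. By induction $\Theta$ is bounded above. By (i), this remains true for all admissible data.

For $t\ge(j-1)\tau$, differentiating the equation expresses $u^{(j)}(t)$ as a polynomial in the quantities $e^{\Theta(t-i\tau)}$ and $\psi^{(r)}(u(t-i\tau))$, $r\ge1$. These quantities and their Fréchet derivatives are bounded. ∎

### 3.2 Asymptotics

Below, $c,c_0,c_1$ denote constants independent of the sequence, and $c$ may change from line to line. The symbols $\ell_1,\ell_2$ denote fixed linear combinations of $\lambda$, $\log L$ and $1$.

**Proposition 4.** *For admissible data and $1\le m\le N+2$, there is a unique time $t_m=Lm(2T+1-h)+o(L)$ with $x(t_m)=1$. It satisfies $x'(t_m)\to k$. There are numbers $U',Q'$ such that*
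$$x_{t_{N+2}}/\Gamma_{U',Q'}\to1\quad\text{uniformly on }[-\tau,0].$$
*If $x_0=\Gamma_{U,Q}$, one may take*
$$U'=\log\bigl(e^Z+e^{AQ-(A-1)U+\ell_1}\bigr)+\log L+c_1,\qquad Q'=\sigma Q-KU'+\ell_2.\tag{11}$$
*The coefficients $l_i$ of $\lambda$ in $\ell_i$ satisfy*
$$z=Aq_0-(A-1)z+l_1,\qquad q_0=\sigma q_0-Kz+l_2.\tag{12}$$

*Proof.* We write "$G_1\sim G_2$ at $s$" if $G_1(t)/G_2(t)\to1$ whenever $t/L\to s$. "On an interval" means at each of its points; the convergence is then uniform on compact subintervals.

We repeatedly use Laplace localisation. If $L^{-1}\log G(Ls)$ converges uniformly to a continuous function, then $\int G$ is asymptotic to the integral over suitable $o(L)$-neighbourhoods of the maximum set. These neighbourhoods can be enlarged at will.

Put $t_0=0$. The times $t_m$ exist by Lemma 2 and the intermediate value theorem. Define
$$X_m(t)=e^tx(t_m+t),\qquad Y_m(t)=\beta^{-1}e^tx(t_m+\tau+t).$$
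By (1),
$$Y_m'(t)=e^tf(x(t_m+t))\le X_m(t).\tag{13}$$
The logarithmic limits of $Y_m'$, $Y_m$ and $X_{m+1}'$ are $g_m$, $I_m$ and $J_m$. In particular, $X_{m+1}$ is asymptotically constant on any interval where $J_m$ is strictly below its running maximum.

Until Step 7, assume $x_0=\Gamma_{U,Q}$.

**Step 1: the outer pieces.** Let $m\ge1$. On $(z-1,z)$ we have $J_{m-1}<z$, so $X_m\sim e^{Z_m}$ there for some $Z_m$. Substitution in (1) gives
$$X_m'(t)\sim\beta e^te^{k(t-\tau-Z_m)}=ne^{k(Z-Z_m)}e^{nt}\quad\text{on }(h-1,h).$$
Localisation and $X_m(0)=1$ force $Z_m=Z+o(1)$. Thus
$$X_m\sim e^Z\ \text{ on }(z-1,z),\qquad X_m'\sim ne^{nt}\ \text{ on }(h-1,h).\tag{14}$$
Hence $x'/x\to k$ near the crossing, which proves that $t_m$ is unique.

The function $X_m$ is also asymptotically constant on the descending side of each tent. For $1\le m\le N+1$, call these constants $e^{Q_m}$ for the left tent (when $m\ne N$) and $e^{P_m}$ for the right tent. Put $P_0=Q_0=Q$. Then
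$$X_m\sim e^{P_m}+e^{nt}\quad\text{on }(\hat p_m,h).\tag{15}$$
For $m=0$, this follows from the formula for $\Gamma$ when $t\le0$, and from the same substitution in (1) when $t>0$.

**Step 2: passing to the next stage.** By (15) and localisation at $0$,
$$Y_m\sim C:=\int_{\mathbb R}e^rf(e^{kr})\,dr\quad\text{on }(0,1).$$
Let $D_m=t_{m+1}-t_m-2\tau$. By (7),
$$X_{m+1}'(t)\sim\beta^{-\kappa}e^{kD_m}e^{nt}\,Y_m(t+D_m)^{-k}\quad\text{on }(z-1,h).\tag{16}$$
Comparison with (14) at $0$ gives $e^{kD_m}\sim n\beta^\kappa C^k$. Inserting this in (16) and using (10), we obtain the following rule:
$$Y_m(t)\sim Ce^a+\tfrac1ne^{nt-kb}\ \text{ at }s\quad\Longrightarrow\quad X_{m+1}'\sim B_{a,\Phi(a,b)}'\ \text{ at }s-1+h,\tag{17}$$
where
$$\Phi(a,b)=kb-\kappa(a+H\lambda)+c_0.$$
If the hypothesis of (17) holds at the vertex of a cell, then by localisation that cell increases $X_{m+1}$ by $(1+o(1))e^{\Phi(a,b)}$. By (9), the middle cells contribute $o(e^Z)$.

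**Step 3: the right cell.** Let $m\le N-1$. We claim that at every $s\in(\hat p_m,0)$,
$$Y_m(t)\sim L(s-\hat p_m)e^{P_m}+\tfrac1ne^{nt}.\tag{18}$$
On $(\hat p_m,0)$ we have $y_m<0$, so $Y_m'\sim X_m$, and (15) applies.

It remains to bound the earlier contributions. Fix a small $\delta>0$. Since $I_m(\hat p_m-\delta)<p_m$, the contribution up to $L(\hat p_m-\delta)$ is exponentially smaller than $e^{P_m}$. By (13) and the monotonicity of $X_m$, the window $|t-L\hat p_m|\le\delta L$ contributes at most $(2+o(1))\delta Le^{P_m}$. Letting $\delta\to0$ proves (18).

Since $p_{m+1}>q_{m+1}$, the right cell dominates all earlier contributions to $X_{m+1}$. Rule (17) gives
$$P_{m+1}=\Phi(P_m+\log L,\,0)+c+o(1).\tag{19}$$

**Step 4: the left cell when $m\ne N$.** Suppose that
$$X_m\sim e^Z+e^{nt-kU_m}\ \text{ at }z,\qquad U_m-Z\to\infty.\tag{20}$$
This holds for $m=0$ with $U_0=U$.

Put $t=U_m+r$. In an $o(L)$-window around $Lz$,
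$$x(t_m+t)\sim e^{Z-U_m-r}+e^{kr},$$
and $e^{-U_m}Y_m'$ is bounded by a constant times $e^r\min(1,e^{-k^2r})$. By dominated convergence, this window contributes $(1+o(1))Ce^{U_m}$ to $Y_m$. On the positive descending side of the tent, $Y_m'\sim e^{nt-kQ_m}$. All other contributions are exponentially smaller. Hence
$$Y_m\sim Ce^{U_m}+\tfrac1ne^{nt-kQ_m}$$
on the interior of the left cell.

By (17),
$$X_{m+1}'\sim B'_{U_m,\Phi(U_m,Q_m)}\tag{21}$$
on the interior of the translated cell, which contains $z$. If $m+1<N$, it follows that (20) holds at stage $m+1$, with
$$U_{m+1}=U_m,\qquad Q_{m+1}=\Phi(U_m,Q_m)+o(1).\tag{22}$$
For $m=N-1$, define $Q_N=\Phi(U_{N-1},Q_{N-1})$.

**Step 5: the left cell at stage $N$.** Put $M=\log(e^Z+e^{Q_N})$. The vertex of the left cell is $v=z+1-k^{-N-2}$. By (14), (21) and (9), $X_N\sim e^M$ on $(z,v)$.

As $N\to\infty$, the point $v+1-h$ tends to $p_*+1-2h$. The right cell of stage $N-1$ has left endpoint tending to $p_*$ and vertex tending to $p_*+1-h$. Since $0<h<1/2$, for large $N$ the point $v+1-h$ lies strictly between these two. Thus (17) and (18) give
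$$X_N\sim e^M+e^{nt-kV}\ \text{ at }v,\qquad V=P_{N-1}+\log L+c.$$

We have $y_N<0$ on $(z,v]$. The argument of Step 3, with $z$ in place of $\hat p_m$, gives
$$Y_N(t)\sim L(s-z)e^M+\tfrac1ne^{nt-kV}\quad\text{at each }s\in(z,v].$$
Apply (17) at $s=z+1-h$ and at $s=v$. The first application proves (20) at stage $N+1$, with
$$U_{N+1}=U':=M+\log L+\log\frac{1-h}{C}.\tag{23}$$
Indeed $U'-Z\ge\log L-O(1)$. The second gives
$$Q_{N+1}=\Phi(U',\,P_{N-1}+\log L)+c+o(1).\tag{24}$$

**Step 6: the return.** Apply Step 4 at stage $N+1$, and put $Q'=\Phi(U',Q_{N+1})$. The middle cell is negligible by (9), and the right cell is negligible because $p_{N+2}<q_0$. Equations (14) and (21) give
$$X_{N+2}\sim e^Z+B_{U',Q'}+e^{nt}\quad\text{on }[-T,0].$$
This is the asserted profile.

Iterating (22) gives $Q_N=AQ-(A-1)U+\ell_1+o(1)$. Since $N-1$ is even, iterating (19) gives $P_{N-1}=\kappa^{N-1}Q+o(1)$ plus a fixed combination of $\lambda,\log L,1$. Together with (23) and (24), these relations prove (11). Dividing them by $L$ and passing to the limit proves (12).

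**Step 7: general admissible data.** For $m\ge1$, Steps 1–3 used only the logarithmic limit. The same is true of (16) for $m=0$. It therefore suffices to establish (20) for $m=1$.

Near $z+1-h$ we have $g_0<I_0$, so $Y_0$ is asymptotically constant there. By (14) and (16), $X_1\sim e^Z+e^{nt-kU_1}$ near $z$, for some $U_1$. By Lemma 3(i), the solution differs by a bounded factor from the one starting at $\Gamma_{U,Q}$. So $t_1$ and $U_1$ change by $O(1)$, and $U_1-Z\to\infty$. Steps 4–6 now give the asserted profile. ∎

## 4. Reduction to a surface

Define $U_*$, $Q_*$ and $\mu$ by
$$U_*=Z+\log L+c_1,\qquad Q_*=\sigma Q_*-KU_*+\ell_2,\qquad \mu=AQ_*-(A-1)U_*+\ell_1-Z.$$
These are linear combinations of $\tau,\lambda,\log L,1$. By (12), their $(\tau,\lambda)$-parts take the values $z,q_0,0$ at $(\tau,\lambda)=(T,1)$. Computing the coefficient of $\tau$ gives
$$\mu=A\Bigl(1-\frac K{\sigma-1}\Bigr)(\tau-T\lambda)+c\log L+c'.$$
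The first coefficient is positive, because $\sigma>k^2$.

For fixed $\tau$, we may therefore use $\mu$ as an affine coordinate for $\log\beta$. Bounded $\mu$ corresponds to $\lambda=L+O(\log L)$. With $U=U_*+\xi$ and $Q=Q_*+\eta$, bounded $(\mu,\xi,\eta)$ give admissible profiles, and (11) becomes exactly the map $F_\mu$ of (2).

Let $\mathcal P(x_0)=x_{t_{N+2}}$. This Poincaré map is defined on an open subset of the full space $\mathcal C$. We need a standard invariant-manifold lemma, with constants independent of the Banach space.

**Lemma 5.** *Let $G$ be a diffeomorphism of $\mathbb R^3$ such that the derivatives of orders $1,\dots,5$ of $G^{\pm1}$ are bounded. Let $W$ be a Banach space. Suppose that*
$$\mathcal Q:\mathbb R^3\times\{\omega\in W:\|\omega\|<1\}\to\mathbb R^3\times W$$
*is $\delta$-close in $C^5$ to $(\zeta,\omega)\mapsto(G(\zeta),0)$. If $\delta$ is small enough, depending only on $G$, then:*

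1. *$\mathcal Q$ has an invariant graph $\omega=\chi(\zeta)$ with $\|\chi\|_{C^4}=O(\delta)$. The induced map $\tilde G$ is a diffeomorphism, $O(\delta)$-close to $G$ in $C^4$.*
2. *On $\|\omega\|<1/2$ there is a map $\Pi$, $C^1$-close to the projection onto $\mathbb R^3$, such that the orbit of $(\zeta,\omega)$ is exponentially asymptotic to that of the point of the graph above $\Pi(\zeta,\omega)$.*

*Proof.* Suppose $\|\chi\|_{C^5}\le1/4$. The first component of $\zeta\mapsto\mathcal Q(\zeta,\chi(\zeta))$ is $O(\delta)$-close to $G$ in $C^5$, so it is a diffeomorphism whose inverse has uniformly bounded derivatives. The second component has $C^5$ norm $O(\delta)$. Thus the image is the graph of a function of $C^5$ norm $O(\delta)$. This graph transform has Lipschitz constant $O(\delta)$ in the sup norm. Its iterates converge uniformly, and hence in $C^4$ by interpolation. This proves the first assertion.

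Replace $\omega$ by $\omega-\chi(\zeta)$. Then $\mathcal Q=(\tilde G+e_1,e_2)$, where $e_i(\zeta,0)=0$ and $\|e_i\|_{C^2}=O(\delta)$. Write $\mathcal Q^j=(\zeta_j,\omega_j)$. Induction gives a constant $b$, depending only on $G$, such that
$$\|D\zeta_j\|\le b^j,\qquad \|\omega_{j+1}\|_{C^1}+\|e_1(\zeta_j,\omega_j)\|_{C^1}\le(b\delta)^{j+1}.$$
The first two derivatives of $\tilde G^{-j}$ grow at most exponentially. Hence $\Pi_j=\tilde G^{-j}\circ\zeta_j$ satisfies $\|\Pi_{j+1}-\Pi_j\|_{C^1}\le(b'\delta)^{j+1}$. Its limit satisfies $\Pi\circ\mathcal Q=\tilde G\circ\Pi$ and $\Pi(\zeta,0)=\zeta$. Therefore $|\tilde G^j\circ\Pi-\zeta_j|=O(\|\omega_j\|)$. ∎

**Proposition 6.** *Over any fixed compact set of $(\mu,\xi,\eta)$ and for large $\tau$, the map $\mathcal P$ has a locally invariant attracting surface, with a projection $\Pi$ as in Lemma 5. The induced maps $F_{\tau,\mu}$ are embeddings. As $\tau\to\infty$ they converge to $F_\mu$ in $C^4$, jointly in $(\mu,\xi,\eta)$.*

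*Proof.* Choose $s_1$ and $s_2$ in the interiors of the positive ascending and descending sides of $\wedge_{z,q_0}$. Then
$$\log\Gamma_{U,Q}(Ls_1)=k(Ls_1-U)+o(1),\qquad \log\Gamma_{U,Q}(Ls_2)=Q-Ls_2+o(1),$$
also after differentiation in $\zeta=(\mu,\xi,\eta)$. The explicit formula shows that each $\zeta$-derivative of $\log\Gamma$ is uniformly bounded.

Let $W$ be the space of continuous functions on $[-\tau,0]$ vanishing at $Ls_1$ and $Ls_2$. The decomposition
$$\log x_0=\log\Gamma_{U_*+\xi,\,Q_*+\eta}+\omega,\qquad\omega\in W,$$
defines coordinates $(\zeta,\omega)$ for $(\lambda,\log x_0)$. On bounded sets, this coordinate map and its inverse have derivatives bounded independently of $\tau$.

By Lemma 3, the limit $x'(t_{N+2})\to k$, and the implicit function theorem, the derivatives of $\mathcal P$ of orders $1,\dots,6$ are uniformly bounded on bounded sets. Proposition 4 applies to arbitrary sequences, so its conclusions are uniform on bounded sets. Thus the $\omega$-component of $\mathcal P$ tends to $0$, and on $\{\omega=0\}$ its $\zeta$-component tends to $(\mu,F_\mu)$.

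Both limits hold in $C^5$. This follows from the one-variable interpolation inequality along lines and polarisation, so the constants do not depend on $W$. Now substitute $\omega=\delta_\tau\tilde\omega$, where $\delta_\tau\to0$ sufficiently slowly. On $\|\tilde\omega\|<1$, the map $\mathcal P$ becomes $o(1)$-close in $C^5$ to $(\mu,F_\mu,0)$.

Finally, modify the function $\log(1+e^r)$ in (2) outside a large compact interval, so that its first derivative is bounded below by a positive constant and all its derivatives are bounded. Then $(\mu,F_\mu)$ becomes a diffeomorphism $G$ as in Lemma 5. Cut off $\mathcal P-(G,0)$ in the variable $\zeta$, outside the given compact set, and apply that lemma. All these maps preserve $\mu$. ∎

## 5. The limiting map is Hénon-like

**Proposition 7.** *After affine changes of coordinates and parameter, $F_\mu^2$ converges as $N\to\infty$ to*
$$R_a^0(\mathsf x,\mathsf y)=(a-\mathsf x^2+\mathsf y,\ 0).$$
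*The convergence is in $C^4$ on compact sets of $(a,\mathsf x,\mathsf y)$. On such sets the Jacobian of $F_\mu^2$ is nonzero, and the ratio of any two of its values tends uniformly to $1$.*

*Proof.* Put
$$\rho=\frac\sigma{KA},\qquad\theta=\frac{1-A^{-1}}K,\qquad E(v)=\frac1\rho\log\Bigl(1+\frac{\rho e^v}{1-\rho}\Bigr).$$
Since $1<\kappa<k$, we have $\sigma\to\infty$, $\rho\to0$ and $\theta\to1/K$. Moreover $E\to e^v$ locally with all derivatives, $E'(0)=1$, and $0<E''/E'<1$. For $v\le0$, the function $E$ and each of its derivatives are $O(e^v)$, uniformly in $N$.

Use the variables
$$\nu=\mu-\log\frac\rho{1-\rho},\qquad w=(A-1)\xi,\qquad v=\nu+A\eta-w.$$
The map (2) becomes
$$w_1=\theta\sigma E(v),\qquad v_1=\nu+\sigma\bigl(v+w-\nu-E(v)\bigr)-w_1.$$
Its second iterate is
$$w_2=\theta\sigma E(v_1),\qquad v_2=\nu+\sigma^2\bigl(v+w-\nu-E(v)\bigr)-(1+\theta)\sigma E(v_1).$$
Rescale by
$$v=2\sigma^{-2}\mathsf x,\qquad w=2\sigma^{-4}\mathsf y,\qquad \nu-\sigma^2(\nu+E(0))=2\sigma^{-2}a.$$

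On compact sets, $\nu+E(0)=O(\sigma^{-2})$. Hence $v_1=-\theta\sigma E(0)+O(1)$, and the derivatives of $v_1$ in $(a,\mathsf x,\mathsf y)$ are $O(\sigma^{-1})$. It follows that $E(v_1)=O(e^{-\sigma/(2K)})$ in $C^4$. Therefore, in $C^4$,
$$\mathsf y_2=o(1),\qquad \mathsf x_2=a+\mathsf y+\tfrac12\sigma^4\bigl(v-E(v)+E(0)\bigr)+o(1)=a+\mathsf y-\mathsf x^2+o(1).$$

The Jacobian of the second iterate is $(\theta\sigma^2)^2E'(v)E'(v_1)$. Both $v$ and $v_1$ vary by $o(1)$, and $|E''/E'|<1$. This proves the last assertion. ∎

## 6. Proof of Theorem 1

We use the unimodal case of the theorem of Wang and Young. It is [WY1, Theorem 3], in the version for interval maps given there, with the Jacobian hypothesis in the bounded-ratio form of [WY2].

**Theorem (Wang–Young).** *Let $R^0_a=(\mathsf f(\mathsf x,\mathsf y,a),0)$ be a $C^3$ family mapping a rectangle $\mathcal R$ into its interior. Suppose that:*

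- *the maps $\mathsf f_a=\mathsf f(\cdot,0,a)$ are unimodal, with a nondegenerate critical point and negative Schwarzian derivative;*
- *at $a_*$, all periodic points are repelling and an iterate of the critical point lands on one of them;*
- *the difference between this iterate and the continued periodic point has nonzero $a$-derivative at $a_*$;*
- *$\partial_{\mathsf y}\mathsf f\ne0$ at the critical point.*

*Let $R_a$ be a family of embeddings of $\mathcal R$, sufficiently $C^3$-close to $R_a^0$ jointly in $(a,\mathsf x,\mathsf y)$, with $\max|\det DR_a|\le2\min|\det DR_a|$. Then, for a positive-measure set of $a$, the map $R_a$ has an ergodic SRB measure for which Lebesgue-almost every point of $\mathcal R$ is generic.*

### The fold

Take $R_a^0$ from Proposition 7, with $a\in[1.54,1.55]$ and $\mathcal R=[-1.7,1.7]\times[-0.1,0.1]$. It maps $\mathcal R$ into its interior, and $\mathsf f_a(\mathsf x)=a-\mathsf x^2$.

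Let $p(a)$ be the positive fixed point of $\mathsf f_a$, and let $a_*=1.543\ldots$ be the real root of $a^3-2a^2+2a-2$. The function
$$\mathsf f_a^2(0)+p(a)=a-a^2+p(a)$$
vanishes at $a_*$ and has derivative $1-2a+(1+2p)^{-1}<0$. Thus $\mathsf f_a^3(0)-p(a)$ has a simple zero at $a_*$. The fixed point is repelling, since $2p>1$. By Singer's theorem, all periodic points of $\mathsf f_{a_*}$ are repelling. So $R_a^0$ satisfies the hypotheses above.

Choose $N$ large using Proposition 7. Then take $\tau$ large using Proposition 6, on a compact set containing a neighbourhood of the rescaled rectangle and its first image. Let $R_a$ be $F_{\tau,\mu}^2$ in the coordinates of Proposition 7.

The family $R_a$ consists of embeddings and is as $C^4$-close to $R_a^0$ as we wish. Its Jacobian ratio is at most $2$, because for fixed $N$ its Jacobian converges uniformly to the nonvanishing Jacobian of $F_\mu^2$. The parameter $a$ is a nonconstant affine function of $\log\beta$.

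### Proof of (a)

The Wang–Young theorem gives a positive-measure set of $\beta$ for which $R_a$ has an SRB measure $\mathfrak m_0$ as stated. Fix such a $\beta$. Lift $\mathfrak m_0$ and $\Omega=\bigcap_jR_a^j(\mathcal R)$ to the invariant surface.

The set
$$\mathcal V_0=\{(\mathsf x,\mathsf y)\in\operatorname{int}\mathcal R,\ \|\tilde\omega\|<1/2\}$$
is open in $\mathcal C$. It is mapped into itself by $\mathcal P^2$, and its iterates converge uniformly to $\Omega\subset\mathcal V_0$. Hence the union $\Lambda$ of the orbits through $\Omega$ is compact, invariant and asymptotically stable.

Let $r(x_0)$ be the return time of $\mathcal P^2$, and put
$$\mathfrak m=\frac1{\int r\,d\mathfrak m_0}\int_\Omega\int_0^{r(x_0)}\delta_{x_t}\,dt\,d\mathfrak m_0(x_0).$$
This measure is invariant and ergodic. It has a positive Lyapunov exponent, equal to that of $\mathfrak m_0$ divided by the mean return time.

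Every backward $\mathcal P^2$-orbit staying in $\mathcal V_0$ lies on the invariant surface. Thus the local unstable manifolds of $\mathcal P^2$ are those of $R_a$. The unstable manifolds of the semiflow correspond to them smoothly along flow lines. Absolute continuity of the conditional measures therefore passes to $\mathfrak m$.

The map from the suspension of $\Omega$ onto $\Lambda$ is finite-to-one. Indeed, from a given point of $\Lambda$, the next return must occur at one of finitely many times in a bounded interval at which $x=1$ and $x'\ge k/2$, and $\mathcal P^2$ is injective on $\Omega$. The entropy formula for the planar SRB measure and Abramov's formula now show that $\mathfrak m$ has positive entropy.

Finally, put $\mathcal V=\mathcal V_0\cap\Pi^{-1}(\operatorname{int}\mathcal R)$. The $\mathcal P^2$-orbit of $x_0\in\mathcal V$ is asymptotic to the orbit on the surface above $\Pi(x_0)$. It is therefore generic for $\mathfrak m_0$ whenever $\Pi(x_0)$ is, which excludes only a null set of values of $\Pi$. For a bounded continuous observable $\Psi$, apply this to the two functions $r$ and $x_0\mapsto\int_0^{r(x_0)}\Psi(x_t)\,dt$. The ratio of their Birkhoff sums shows that the time averages of $\Psi$ converge to $\int\Psi\,d\mathfrak m$.

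### Proof of (b) and (c)

We use a scalar tangency function, as in [C]. The fixed point $(p(a),0)$ of $R_a^0$ has multipliers $-2p(a)$ and $0$. Its local unstable manifold lies on $\mathsf y=0$. Its local stable manifold lies on $a-\mathsf x^2+\mathsf y=p(a)$.

The inverse branch $\mathsf x\mapsto\sqrt{a_*-\mathsf x}$ is a contraction of $[0,1.25]$. Hence there are $s_*$ arbitrarily near $p(a_*)$ and an integer $j$ such that $\mathsf f_{a_*}^j(s_*)=0$ and $(\mathsf f_{a_*}^j)'(s_*)\ne0$.

Evaluate the defining function of the local stable manifold on the $(j+3)$-rd image of the local unstable manifold. The result is
$$g(s,a)=\mathsf f_a^{j+4}(s)-p(a).$$
At $(s_*,a_*)$ it satisfies
$$g=\partial_sg=0,\qquad\partial_s^2g\ne0,\qquad\partial_ag\ne0.\tag{25}$$

Local invariant manifolds of a hyperbolic fixed point vary continuously in $C^2$, jointly with the parameter, under $C^4$-small perturbations of the family. This does not require the limiting map to be invertible; compare [PT, Chapter 6]. By (25), $(s_*,a_*)$ is a nondegenerate zero of $(g,\partial_sg)$. So (25) holds at a nearby point for the tangency function of $R_a$.

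This is a generically unfolding quadratic homoclinic tangency of a dissipative saddle. In $\mathcal V$, the stable manifold is the preimage under $\Pi$ of the planar one, so the same statement holds for the periodic orbit of (1). On one side of the tangency parameter, $g(\cdot,a)$ has two simple zeros. These are transverse homoclinic points, and the Smale–Birkhoff theorem completes the proof of (b).

For (c) we use the Newhouse–Robinson theorem [R; PT, Chapter 6]. It states that a $C^3$ family of surface diffeomorphisms generically unfolding a quadratic homoclinic tangency of a dissipative saddle has nearby parameter intervals in which a residual set of parameters has infinitely many sinks. Our surface is normally attracting, so these sinks give asymptotically stable periodic orbits of (1). ∎

**Remark.** The existence of a physical SRB measure also follows from Propositions 6 and 7 by Berger's theorem [B], which has no Jacobian hypothesis. That theorem applies to every $C^2$-small perturbation of the family $(\mathsf x,\mathsf y)\mapsto(\mathsf x^2+a,0)$. Our family takes this form after changing signs and rescaling $\mathsf y$. This route gives a basin of positive, rather than full, measure on the surface.
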